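# Dynamics near the ground state of the energy-critical heat equation: dimension six without decay or symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all solutions of $u_t=\Delta u+|u|u$ on $\mathbb R^6$ that start near the ground state in $\dot H^1$, with no $L^2$ assumption and no symmetry. They dissipate, blow up with type I rate, or are global and approach a bubble with a fixed centre and an explicit scale. The classification extends to infinite-energy perturbations in a critical Besov space. In every dimension $n\ge3$, a Lipschitz hypersurface separates dissipation from type I blow-up near the ground state. In dimension five, $H^1$-small perturbations on this hypersurface converge to a ground state.

## 1. Introduction

Let $n\ge3$, $p=\frac{n+2}{n-2}$ and $f(u)=|u|^{p-1}u$. We study
$$u_t=\Delta u+f(u)\quad\text{on }\mathbb R^n\times(0,T),\qquad u(0)=u_0,$$
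where $T$ is the maximal existence time. Set
$$Q(x)=\Big(1+\frac{|x|^2}{n(n-2)}\Big)^{-\frac{n-2}2},\qquad \phi_{\lambda,z}(x)=\lambda^{-\frac{n-2}2}\phi\Big(\frac{x-z}\lambda\Big),\qquad \mathcal M=\{Q_{\lambda,z}\}.$$
Blow-up at $T<\infty$ is of *type I* if $\|u(t)\|_\infty=O((T-t)^{-1/(p-1)})$ as $t\to T$, and of *type II* otherwise. A solution *dissipates* if $T=\infty$, $\|u(t)\|_\infty=O(t^{-1/(p-1)})$ and, when $u_0\in\dot H^1$, $\|u(t)\|_{\dot H^1}\to0$.

### Previous results

- For $n\ge7$, Collot, Merle and Raphaël [CMR] proved that data close to $Q$ in $\dot H^1$ lead to dissipation, type I blow-up, or convergence to an element of $\mathcal M$. They remarked that the last regime could be shown to form a hypersurface, and they left $3\le n\le6$ open.
- Harada [H1] proved the same trichotomy for $n=6$, assuming also $u_0\in L^2$. In [H2] he constructed radial $\dot H^1(\mathbb R^6)$ solutions whose scale tends to $0$, tends to $\infty$, or oscillates.
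- Jeong and Kim [JK] classified all *radial* $\dot H^1$-bounded solutions for $n=6$, including bubble towers. A positive outermost bubble has scale $(\ell+o(1))\exp(\frac5{16}\int_1^{\sqrt t}u_0(r)r\,dr)$. Laws of this kind go back to Gustafson, Nakanishi and Tsai [GNT].
- Hisa, Takahashi and Zhanpeisov [HTZ] constructed particular radial infinite-energy solutions for $n=6$, with $|x|^{-2}$ tails and scale comparable to a power of $t$.
- Without symmetry, Aryan [A] proved a bubble decomposition that does not determine scales or centres. The rigidity results of Kim and Merle [KM] concern $n\ge7$.

### New results

The first theorem removes both the $L^2$ hypothesis of [H1] and, near $Q$, the radial hypothesis of [JK].

**Theorem 1.** *Let $n=6$. There is $\eta>0$ such that, if $\|u_0-Q\|_{\dot H^1}<\eta$, exactly one of the following holds.*

1. *$u$ dissipates.*
2. *$u$ blows up with type I rate.*
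3. *$u$ is global, and there are $\ell>0$ and $z_\infty\in\mathbb R^6$ such that $\|u(t)-Q_{\lambda(t),z_\infty}\|_{\dot H^1}\to0$, where*
$$\lambda(t)=\ell\exp\Big(\frac5{16\pi^3}I(\sqrt t)\Big),\qquad I(R)=\int_{1<|x|<R}\frac{u_0(x)}{|x|^4}\,dx.$$

*In case 3, $u(t)$ converges to a ground state if and only if $I(R)$ has a finite limit. This holds whenever $u_0\in L^r$ for some $1\le r<3$. However, for a Baire-generic datum in case 3, $\liminf\lambda(t)=0$ and $\limsup\lambda(t)=\infty$.*

Taking $r=2$ recovers the main theorem of [H1].

To go beyond finite energy, put $q=2p$ and $\theta=\min(1,p-1)$. Let $X=\dot B^{-2/q}_{q,\infty}$ be the Banach space of tempered distributions with
$$\|h\|_X=\sup_{t>0}t^{1/q}\|e^{t\Delta}h\|_q<\infty.$$
This norm is invariant under $h\mapsto h_{\lambda,z}$, and $\dot H^1\subset L^{p+1}\subset L^{p+1,\infty}\subset X$.

The operator $H=\Delta+f'(Q)$ has one positive eigenvalue $e_0$. Its eigenfunction $Y$ is positive and Schwartz, and we take $\|Y\|_2=1$. Moreover $H\le0$ on $Y^\perp$ [CMR, Proposition 2.2]. We write $(\cdot,\cdot)$ for the $L^2$ pairing.

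**Theorem 2.** *Let $\mathcal X=\dot H^1$ with $n\ge3$, or $\mathcal X=X$ with $n\ge6$. For small $\eta>0$, let $\mathcal B=\{r\in\mathcal X:(r,Y)=0,\ \|r\|_{\mathcal X}<\eta\}$. There is a Lipschitz function $\varphi:\mathcal B\to(-\eta,\eta)$, with $\varphi(0)=0$, such that the following hold for $u_0=Q+bY+r$, $|b|<\eta$, $r\in\mathcal B$.*

1. *If $b<\varphi(r)$, then $u$ dissipates.*
2. *If $b>\varphi(r)$, then $u$ blows up with type I rate.*
3. *If $b=\varphi(r)$, then $u$ does neither, and $\sup_{t<T}\operatorname{dist}_{\mathcal X}(u(t),\mathcal M)\le C\|u_0-Q\|_{\mathcal X}^\theta$. When $\mathcal X=\dot H^1$, either $u$ blows up with type II rate, or $T=\infty$ and $\operatorname{dist}_{\dot H^1}(u(t),\mathcal M)\to0$.*

We call the solutions in case 3 *threshold solutions*.

**Theorem 3.** *Let $u$ be a threshold solution and $h=u_0-Q$. If $n\ge6$, assume $\|h\|_X$ is sufficiently small, and let $v$ be the global solution of the same equation with datum $h$. If $n=5$, assume $\|h\|_{H^1}$ is sufficiently small, and let $v=0$. Then $T=\infty$, and there are $\gamma>0$, $\ell>0$ and $z_\infty\in\mathbb R^n$ such that*
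$$\|u(t)-v(t)-Q_{\lambda_*(t),z_\infty}\|_{\dot H^1}=O(t^{-\gamma}),\qquad \lambda_*(t)^{\frac{n-2}2}\|u(t)\|_\infty\to1,$$
*where*
$$\lambda_*(t)=\ell\exp\Big(\frac54\int_1^tv(0,s)\,ds\Big)\quad(n=6),\qquad\lambda_*(t)=\ell\quad(n\ne6).$$
*For $n=6$ any $\gamma<1/2$ is allowed, with the smallness condition depending on $\gamma$.*

**Corollary 4.** *In Theorem 3 with $n=6$, suppose $u_0-h_*\in L^2$, where $h_*$ is homogeneous of degree $-2$ and small in $X$. Let $v_*$ be the solution with datum $h_*$, and let $A=v_*(0,1)$. Then $t^{5A/2}\|u(t)\|_\infty$ has a finite positive limit.*

Thus the rate found in the examples of [HTZ] holds for every such threshold solution, radial or not.

We do not determine threshold rates for $n=3,4$, or for $n=5$ without smallness in $L^2$. We also do not treat several bubbles.

**Method.** Modulation, the use of energy dissipation and the use of ancient solutions follow [CMR]. Adding an $L^2$ estimate is an idea of [H1]. Superposing a bubble on a small nonlinear solution appears in [HTZ], and obtaining the hypersurface as a threshold is in the spirit of [KNS].

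Our main point is that $w=u-v$ lies in $H^1$ even when $u$ has infinite energy. Hardy's inequality *in time* makes the energy of $w$ almost monotone, and its weighted form gives polynomial decay.

## 2. The Cauchy problem

We use the heat estimates
$$\|\nabla e^{t\Delta}\phi\|_2+\|e^{t\Delta}\phi\|_{p+1}+t^{1/q}\|e^{t\Delta}\phi\|_q\le Ct^{-1/2}\|\phi\|_2. \tag{2.1}$$
The identity $Y=e^\Delta Y-\int_0^1e^{s\Delta}\Delta Y\,ds$ gives $|(h,Y)|\le C\|h\|_X$.

Let $N(\epsilon)=f(Q+\epsilon)-f(Q)-f'(Q)\epsilon$. With $m=|\epsilon_1|+|\epsilon_2|$,
$$|N(\epsilon_1)-N(\epsilon_2)|\le C(m^{p-1}+Q^{p-1-\theta}m^\theta)|\epsilon_1-\epsilon_2|. \tag{2.2}$$

Since $q>n(p-1)/2$, the equation is locally well posed in $L^q$, with existence time and smoothing estimates uniform on bounded sets [W, BC]. Solutions are bounded and classical for $0<t<T$, and they obey the comparison principle. At such times, $u(t)\in L^q$ and $u(t),\nabla u(t),u_t(t)\in L^\infty$ depend continuously on the datum.

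Lemmas 5 and 6 construct mild solutions for data near $0$ or $Q$ in $X$. We continue them by the $L^q$ theory. The contraction estimate gives uniqueness among mild solutions for which $\limsup_{t\to0}t^{1/q}\|u(t)\|_q$ is small. In particular, they agree with the usual solutions for data in $\dot H^1$ or $L^q$. By (2.1) and Duhamel's formula, $u(t)\in X$ depends continuously on $u_0\in X$ for every $t<T$.

The next lemma is standard; compare [CW].

**Lemma 5.** *If $\|h\|_X$ is small, the solution $v$ with datum $h$ is global, and*
$$\|v(t)\|_X+t^{1/q}\|v(t)\|_q+t^{\frac1{p-1}}\big(\|v(t)\|_\infty+\sqrt t\,\|\nabla v(t)\|_\infty\big)\le C\|h\|_X.$$
*If also $h\in\dot H^1$, then $\|v(t)\|_{\dot H^1}\to0$.*

*Proof.* We have $\|f(v)\|_2=\|v\|_q^p$ and $p/q=1/2$. By (2.1), the Duhamel map is a contraction on a small ball for the norm $\sup_t t^{1/q}\|v(t)\|_q$. Its integral term is bounded in $\dot H^1\subset X$. The uniform bounds follow at $t=1$ from $L^q$ smoothing, and at other times by scaling.

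If $h\in\dot H^1$, density gives $t^{1/q}\|e^{t\Delta}h\|_q+\|\nabla e^{t\Delta}h\|_2\to0$. Substituting $s=t\tau$ in Duhamel's formula shows that $m=\limsup_{t\to\infty}t^{1/q}\|v(t)\|_q$ satisfies $m\le Cm^p$. Since $m$ is small, $m=0$. The same substitution and dominated convergence give $\|\nabla v(t)\|_2\to0$. ∎

Write $Q+\Phi_t(h)$ for the solution with datum $Q+h$.

**Lemma 6.** *For $h\in X$ and $t\ge0$,*
$$\|e^{tH}h-e^{e_0t}(h,Y)Y\|_X\le C(1+t)\|h\|_X. \tag{2.3}$$
*There is $\sigma_0>0$ with the following property. If $\sigma=e^{e_0t}\max(\|h_1\|_X,\|h_2\|_X)\le\sigma_0$, then both solutions exist on $[0,t]$ and*
$$\|\Phi_t(h_1)-\Phi_t(h_2)-e^{tH}(h_1-h_2)\|_X\le C\sigma^\theta e^{e_0t}\|h_1-h_2\|_X. \tag{2.4}$$
*Moreover, $s^{1/q}\|\Phi_s(h)\|_q\le C\|h\|_X$ for $0<s\le1$ and small $h$.*

*Proof.* Write $\underline t=\min(t,1)$ and $P\phi=\phi-(\phi,Y)Y$. We have $|e^{tH}\phi|\le e^{pt}e^{t\Delta}|\phi|$, and $e^{tH}P$ is a contraction on $L^2$. Hence (2.1) gives
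$$\|e^{tH}P\phi\|_X+\underline t^{1/q}\|e^{tH}P\phi\|_q\le C\underline t^{-1/2}\|\phi\|_2.$$
Without $P$, the same bound holds with an extra factor $e^{e_0t}$.

For $h\in X$, the linear flow is given by
$$e^{tH}h=e^{t\Delta}h+\int_0^te^{(t-s)H}\big(f'(Q)e^{s\Delta}h\big)\,ds,$$
and $\|f'(Q)e^{s\Delta}h\|_2\le Cs^{-1/q}\|h\|_X$. Therefore
$$\|Pe^{tH}h\|_X+\underline t^{1/q}\|Pe^{tH}h\|_q\le C(1+t)\|h\|_X.$$
Since $(e^{tH}h,Y)=e^{e_0t}(h,Y)$, this proves (2.3).

We now solve $\epsilon(s)=e^{sH}h+\int_0^se^{(s-\tau)H}N(\epsilon(\tau))\,d\tau$ in the norm
$$\|\epsilon\|_*=\sup_{0<s\le t}e^{-e_0s}\underline s^{1/q}\|\epsilon(s)\|_q.$$
On a ball of radius $C_1\sigma e^{-e_0t}$, (2.2) and Hölder's inequality give
$$\|N(\epsilon_1(\tau))-N(\epsilon_2(\tau))\|_2\le C\sigma^\theta e^{\theta e_0(\tau-t)}e^{e_0\tau}\underline\tau^{-1/2}\|\epsilon_1-\epsilon_2\|_*.$$
For $k\in\{0,1/q\}$ and $s\le t$,
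$$\int_0^s\min(s-\tau,1)^{-\frac12-k}\,\underline\tau^{-\frac12}e^{\theta e_0(\tau-t)}\,d\tau\le C\underline s^{-k}.$$
The case $k=1/q$ gives a contraction, with $\|\epsilon_1-\epsilon_2\|_*\le C\|h_1-h_2\|_X$. The case $k=0$ then gives (2.4). ∎

## 3. Ejection from arbitrarily wide cones

**Proposition 7.** *Let $n\ge3$ and $K>\|Y\|_X$. There is $\delta_K>0$ with the following property. Define*
$$\mathcal C^\pm=\{h\in X:\ \|h\|_X<\delta_K,\ \|h\|_X<\pm K(h,Y)\}.$$
*The solution with datum $Q+h$ dissipates if $h\in\mathcal C^-$, and blows up with type I rate if $h\in\mathcal C^+$.*

*Proof.* Take any sequence $h_k\to0$ in $X$ with $\|h_k\|_X<K|a_k|$, where $a_k=(h_k,Y)$ has a fixed sign. It suffices to prove the conclusion for the corresponding solutions $u_k$ when $k$ is large.

**Step 1: a monotone limit.** Let $c$ have the sign of $a_k$, with $|c|$ small depending on $K$. Define $t_k\to\infty$ by $a_ke^{e_0t_k}=c$. For fixed $l\ge0$, Lemma 6 gives
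$$\limsup_k\|\Phi_{t_k-l}(h_k)-ce^{-e_0l}Y\|_X\le C(K|c|e^{-e_0l})^{1+\theta}.$$
Applying the lemma over a further time $l$, we obtain
$$\limsup_k\|\Phi_{t_k}(h_k)-\Phi_l(ce^{-e_0l}Y)\|_X\le Ce^{-\theta e_0l}.$$
By the triangle inequality, the limit $W(c)=Q+\lim_{l\to\infty}\Phi_l(ce^{-e_0l}Y)$ exists in $X$, and $u_k(t_k)\to W(c)$. Also $(W(c)-Q,Y)=c+O(|c|^{1+\theta})$.

Fix such a small $c$. By the semigroup property, $U(t)=W(ce^{e_0t})$ is a solution for $t\le0$, and we continue it forward. It tends to $Q$ as $t\to-\infty$ and is not stationary. By comparison, $W$ is nondecreasing in $c$. Thus $cU_t\ge0$ for $t\le0$, and the maximum principle extends this to all times.

Shift the time of $u_k$ by $t_k$. The convergence above, applied with $ce^{-e_0}$, gives $u_k(-1)\to U(-1)$ in $X$. Hence $u_k(0)\to U(0)$ and $\partial_tu_k(0)\to U_t(0)$ uniformly.

**Step 2: $c<0$.** Comparison gives $0\le U\le Q$. So $U$ is global and decreases to a steady state $U_\infty$ with $0\le U_\infty\le Q$ and $U_\infty\ne Q$. Every positive steady state belongs to $\mathcal M$ [CGS], and therefore has the same $L^{p+1}$ norm as $Q$. Hence $U_\infty=0$.

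By dominated convergence, $U(t)\to0$ in $L^{p+1}\subset X$. Continuous dependence and Lemma 5 show that $u_k$ dissipates for large $k$.

**Step 3: $c>0$, a bound on the lifespan.** Now $U\ge Q$. Write $u=u_k$. Following Kaplan [Ka], put $A(t)=(u(t)-Q,Y)$. Then $A(0)\ge c/2$ and
$$A'=e_0A+(N(u-Q),Y).$$
Fix $m\in(0,1]$ with $m^p\int Y\le e_0c/4$. As long as $u\ge-m$, convexity of $u_+^p$ gives $N(u-Q)\ge-m^p$. We also have $N(u-Q)\ge\frac12u_+^p-C$. Using Jensen's inequality, we obtain both
$$A'\ge e_0A/2\qquad\text{and}\qquad A'\ge c_1A^p-C.$$
These inequalities force blow-up before a time $T_*$ independent of $k$.

Since $\inf u_k(0)\ge-o(1)$, comparison with the ODE gives $u_k\ge-m$ for $0\le t<\min(T,T_*)$ when $k$ is large. Thus $T\le T_*$, and $u\ge-1$ on $[0,T)$.

**Step 4: the rate.** We use a variant of the Friedman–McLeod argument [FM]. Put $\chi=\frac12e^{-pT_*}$.

The strong maximum principle gives $U_t(0)>0$. Also $U(x,0)\to0$ as $|x|\to\infty$, since $U(0)\in L^q\cap W^{1,\infty}$. So there is $\delta>0$ with $U_t(0)\ge\delta(U(0)^p-\chi/2)$. For large $k$ it follows that
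$$u_t(0)\ge\delta(u_+(0)^p-\chi).$$

Let $\beta=\chi e^{pt}\le1/2$ and $\mathcal L=\partial_t-\Delta-f'(u)$. In distributions, $\mathcal Lu_t=0$, and $\mathcal L(u_+^p)\le0$ by convexity. Since $u\ge-1$,
$$\mathcal L\big((1-\beta)u_+^p-\beta\big)\le p\beta\big(|u|^{p-1}-1-u_+^p\big)\le0.$$
The maximum principle yields
$$u_t\ge\delta\big((1-\beta)u_+^p-\beta\big)\ge\tfrac\delta2(u_+^p-1).$$
Once $u_+(x,t)^p\ge2$, we therefore have $u_t\ge\delta u^p/4$ at the point $x$ until time $T$. Integration gives $u(x,t)^{1-p}\ge\delta(p-1)(T-t)/4$. Together with $u\ge-1$, this is the type I bound. ∎

Call a solution *$\pm$-ejected* if $u(t)=(Q+h)_{\lambda,z}$ for some $t\in[0,T)$, some $(\lambda,z)$ and some $h\in\mathcal C^\pm$. Both conditions are open in the datum. By Proposition 7 they are mutually exclusive. We fix $K$ in the next section.

## 4. Solutions that are not ejected

Let $E(w)=\frac12\|\nabla w\|_2^2-\frac1{p+1}\|w\|_{p+1}^{p+1}$ and $\Lambda=\frac{n-2}2+y\cdot\nabla$. Set $Z_0=\Lambda Q$ and $Z_j=\partial_jQ$ for $1\le j\le n$. These functions span the kernel of $H$ in $\dot H^1$ [BE]. Choose $\Psi_j\in C_c^\infty$ with $(Z_i,\Psi_j)=\delta_{ij}$.

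**Lemma 8.** *If $\operatorname{dist}_{\dot H^1}(w,\mathcal M)$ is small, there are parameters $(\lambda,z)$, depending smoothly on $w$, such that*
$$w=(Q+\epsilon)_{\lambda,z},\qquad(\epsilon,\Psi_j)=0,\qquad\|\nabla\epsilon\|_2\le C\operatorname{dist}_{\dot H^1}(w,\mathcal M).$$
*With $a=(\epsilon,Y)$, the following hold.*

*(i) Both $E(w)-E(Q)$ and $-(H\epsilon+N(\epsilon),\epsilon)$ lie between $c\|\nabla\epsilon\|_2^2-Ca^2$ and $C\|\nabla\epsilon\|_2^2$.*

*(ii) If $n\ge5$ and $w\in H^2$, then*
$$\|N(\epsilon)\|_2\le C\|\nabla\epsilon\|_2^\theta\|\Delta\epsilon\|_2,\qquad\|\Delta\epsilon\|_2\le C\lambda\|\Delta w+f(w)\|_2.$$

*(iii) Along a curve with $w_t\in L^2$, we have $|\lambda'|+|z'|+\lambda|a'|\le C\|w_t\|_2$.*

*Proof.* The decomposition follows from the implicit function theorem, as in [H1, Lemmas 2.6–2.7].

(i) The form $-(H\epsilon,\epsilon)+2e_0(\epsilon,Y)^2$ is nonnegative on $\dot H^1$ and vanishes only on $\ker H$. It differs from $\|\nabla\epsilon\|_2^2$ by a weakly continuous form. It is therefore coercive under the orthogonality conditions. By (2.2), the nonlinear errors are $O(\|\nabla\epsilon\|_2^{2+\theta})$.

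(ii) The first bound follows from (2.2), Sobolev's inequality, and Hölder's inequality with exponents $n/2$ and $2n/(n-4)$.

If $\phi\in\dot H^2$ and $H\phi=0$, then $f'(Q)\phi\in L^{2n/(n+2)}$, so $\phi\in\dot H^1$. Multiplication by $f'(Q)$ is compact from $\dot H^2$ to $L^2$. A weak compactness argument thus gives $\|\Delta\epsilon\|_2\le C\|H\epsilon\|_2$ under the orthogonality conditions. Since $\lambda\|\Delta w+f(w)\|_2=\|H\epsilon+N(\epsilon)\|_2$, the second bound follows by absorbing $N(\epsilon)$.

(iii) For a Schwartz function $\psi$,
$$\lambda\frac d{dt}(\epsilon,\psi)=O(\|w_t\|_2)+\lambda'(\Lambda(Q+\epsilon),\psi)+z'\cdot(\nabla(Q+\epsilon),\psi).$$
Taking $\psi=\Psi_j$ gives a linear system for $(\lambda',z')$ whose matrix is close to the identity. Then take $\psi=Y$. ∎

Let $h=u_0-Q$. We work in two settings, with $\mu$ small in each.

- **Setting I:** $n\ge3$, $v=0$ and $\mu=\|h\|_{\dot H^1}$. For Theorem 3 with $n=5$, take $\mu=\|h\|_{H^1}$ instead.
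- **Setting II:** $n\ge6$, $v$ is given by Lemma 5 with datum $h$, and $\mu=\|h\|_X^\theta$.

Put $w=u-v$. Then
$$w_t=\Delta w+f(w)+F,\qquad F=G(v,w):=f(v+w)-f(v)-f(w).$$
In Setting I, $F=0$. In Setting II we have $p\le2$, so
$$|\partial_wG(v,w)|\le p|v|^{p-1},\qquad\text{and hence}\qquad|F|\le C\mu t^{-1}|w|. \tag{4.1}$$

In Setting II the linear evolution of $h$ cancels:
$$w(t)-Q=\int_0^te^{(t-s)\Delta}\big(f(u)-f(Q)-f(v)\big)\,ds.$$
For $s\le1$, Lemmas 5 and 6 bound the source in $L^2$ by $C\mu s^{-1/2}$. Thus
$$\|w(1)-Q\|_{H^1}\le C\mu. \tag{4.2}$$
In Setting I the same argument gives $\sup_{t\le1}\|u(t)-Q\|_{\dot H^1}\le C\mu$. It also gives (4.2) when $\mu=\|h\|_{H^1}$.

By $L^2$ maximal regularity, $w\in C([1,T);\dot H^1)$ and $w_t,\Delta w\in L^2_{\rm loc}([1,T);L^2)$. When $n\ge5$ and (4.2) holds, also $w(t)\in L^2$. Define
$$\mathcal E=E(w)-E(Q),\qquad D^2=\|w_t\|_2^2+\|\Delta w+f(w)\|_2^2.$$
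Then, almost everywhere,
$$\mathcal E'=-(\Delta w+f(w),w_t)=-\tfrac12D^2+\tfrac12\|F\|_2^2. \tag{4.3}$$

**Lemma 9.** *Let $0<\kappa<1$, $R\ge1$ and $\omega(t)=\min(t,R)^\kappa$. If $\mu$ is small depending only on $\kappa$ and $n$, then for $1\le t<T$,*
$$\omega(t)\mathcal E(t)+\frac14\int_1^t\omega D^2\le C_\kappa\mu^2+\int_1^t\omega'\mathcal E. \tag{4.4}$$

*Proof.* We have $\mathcal E(1)\le C\mu^2$, so Setting I follows at once from (4.3).

In Setting II put $m(t)=\|w(t)\|_2$, so that $|m'|\le D$ and $m(1)\le C$. Since $-(\omega/s)'\ge(1-\kappa)\omega/s^2$, integration by parts gives
$$(1-\kappa)\int_1^t\frac{\omega m^2}{s^2}\le m(1)^2+2\int_1^t\frac{\omega mD}s.$$
By Young's inequality and (4.1),
$$\int_1^t\omega\|F\|_2^2\le C\mu^2\int_1^t\frac{\omega m^2}{s^2}\le C_\kappa\mu^2\Big(1+\int_1^t\omega D^2\Big).$$
Multiply (4.3) by $\omega$, integrate, and absorb the last term. ∎

**Lemma 10.** *Fix $K$ sufficiently large, depending on $n$. If $\mu$ is small and $u$ is not ejected, then Lemma 8 applies to $w(t)$ throughout $[1,T)$, and*
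$$\sup_{1\le t<T}\|\nabla\epsilon(t)\|_2^2+\int_1^TD^2\le C\mu^2. \tag{4.5}$$
*Moreover, $\sup_{0\le t<T}\operatorname{dist}_X(u(t),\mathcal M)\le C\mu$, and*
$$\lambda(t)^2\le T-t,\qquad\lambda(t)^2\le Ct. \tag{4.6}$$

*Proof.* Choose $\delta_1\ll\delta_K$. Consider the maximal interval starting at $1$ on which $\operatorname{dist}_{\dot H^1}(w,\mathcal M)<\delta_1$. Write $v=\tilde v_{\lambda,z}$, so that $u=(Q+\epsilon+\tilde v)_{\lambda,z}$ and $\|\epsilon+\tilde v\|_X<\delta_K$.

Since $u$ is not ejected, $|(\epsilon+\tilde v,Y)|\le K^{-1}\|\epsilon+\tilde v\|_X$. Therefore
$$|a|\le CK^{-1}\|\nabla\epsilon\|_2+C\|v\|_X. \tag{4.7}$$
For large $K$, Lemma 8(i) gives $\|\nabla\epsilon\|_2^2\le C\mathcal E+C\mu^2$. Inequality (4.4) with $R=1$ now gives (4.5) on this interval. For small $\mu$, continuity shows that the interval is $[1,T)$. The distance bound follows from (4.5) and Lemmas 5 and 6.

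Lemma 6, rescaled, shows that $u$ exists for a further time $\lambda(t)^2$. Finally, $\lambda(t)\le C+C\int_1^tD\le C\sqrt t$. ∎

## 5. Proof of Theorem 2

We also require $K>2\|Y\|_X+\sup_{\|r\|_{\mathcal X}\le1}\|r\|_X$ for each admissible choice of $\mathcal X$.

**Lemma 11.** *Let $u_1,u_2$ have data sufficiently close to $Q$ in $\mathcal X$, and suppose $u_1$ is not ejected. If $d=u_2(0)-u_1(0)$ satisfies $\|d\|_X<\pm K(d,Y)$, then $u_2$ is $\pm$-ejected.*

*Proof.* Choose $r_0>0$ such that $\|\xi\|_X\le2r_0$ implies
$$\|Y+\xi\|_X<K(Y+\xi,Y),\qquad\tfrac12\le(Y+\xi,Y)\le2.$$
We choose, in this order, a large $L$ with $e^{e_0L}\ge4$, a small $b_0$, and $\rho\ll b_0$. By Lemma 10 we may assume that $\operatorname{dist}_X(u_1(t),\mathcal M)<\rho$ for all $t$.

Suppose that at some time, after a common rescaling and translation,
$$\|u_1-Q\|_X\le\rho,\qquad\|u_2-u_1\|_X<K|b|,\qquad|b|\le b_0,$$
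where $b=(u_2-u_1,Y)$. This holds initially. By Lemma 6, both solutions exist for a further time $L$. Their difference is then $be^{e_0L}(Y+\xi)$, where
$$\|\xi\|_X\le CK(1+L)e^{-e_0L}+C_{K,L}(\rho+b_0)^\theta\le r_0/2.$$

At this new time, $u_1$ is within $C_L\rho$ of $Q$ and within $\rho$ of some $Q_{\lambda,z}$. As $\rho\to0$, this forces $(\lambda,z)\to(1,0)$, because $Q_{\lambda,z}$ tends to zero in distributions when the parameters leave every compact set.

Rescale and translate so that $Q_{\lambda,z}$ becomes $Q$. This operation is an isometry of $X$ and moves $Y$ by $o(1)$. The difference therefore has the same form, now with $\|\xi\|_X\le r_0$. It again satisfies the cone condition, and its $Y$-coefficient $b'$ obeys $2\le b'/b\le2e^{e_0L}$.

Iterate until $|b'|>b_0$ for the first time. At that step $|b|e^{e_0L}\ge b_0/2$, so
$$u_2-Q=be^{e_0L}(Y+\xi'),\qquad\|\xi'\|_X\le r_0+2\rho/b_0\le2r_0.$$
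Its norm is at most $Ce^{e_0L}b_0<\delta_K$. Hence $u_2-Q\in\mathcal C^\pm$. ∎

**The graph.** For $r\in\mathcal B$ we have $\pm\eta Y+r\in\mathcal C^\pm$. The two ejection conditions are open and disjoint. So some $b=\varphi(r)\in(-\eta,\eta)$ gives a solution that is not ejected.

By Lemma 11, larger $b$ give $+$-ejected solutions and smaller $b$ give $-$-ejected ones. Proposition 7 then gives assertions 1 and 2. Since $Q$ is stationary, $\varphi(0)=0$.

Lemma 11 applied to two points of the graph gives
$$K|\varphi(r_1)-\varphi(r_2)|\le|\varphi(r_1)-\varphi(r_2)|\,\|Y\|_X+\|r_1-r_2\|_X.$$
Thus $\varphi$ is Lipschitz. The distance bound in assertion 3 was proved in Section 4.

When $\mathcal X=X$, Section 6 shows that solutions that are not ejected are global and do not dissipate. It remains to treat $\mathcal X=\dot H^1$, in Setting I.

**Finite $T$.** By (4.6), $\lambda(t)\to0$. Hence $\lambda(t)\le C\int_t^TD=o(\sqrt{T-t})$. Since $(Q+\epsilon,Y)\ge c$, we have $\|u(t)\|_\infty\ge c\lambda^{-(n-2)/2}$. The blow-up is therefore of type II.

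**Infinite $T$.** Since $D\in L^2(1,\infty)$, both $\lambda(t)$ and $\|u(t)-u(1)\|_2$ are $o(\sqrt t)$. Let $g=u-Q_{\lambda,z}$, and let $\Pi_t$ be the Fourier projection onto frequencies at most $t^{-1/2}$. Then
$$\|\nabla\Pi_tg\|_2\le\|\nabla\Pi_tu(1)\|_2+t^{-1/2}\|u(t)-u(1)\|_2+\|\nabla\Pi_tQ_{\lambda,z}\|_2\to0.$$
The function $u_t=\Delta u+f(u)$ is bounded in $\dot H^{-1}$. By (4.7) and Lemma 8(i),
$$c\|\nabla\epsilon\|_2^2\le-\langle u_t,g\rangle\le C\|\nabla\Pi_tg\|_2+\sqrt t\,\|u_t\|_2\|\nabla g\|_2.$$
Because $D\in L^2$, the right side tends to zero along a sequence of times. Finally, $\mathcal E$ is nonincreasing and comparable to $\|\nabla\epsilon\|_2^2$. Hence $\|\nabla\epsilon(t)\|_2\to0$. ∎

## 6. Proof of Theorem 3

Let $u$ be a solution that is not ejected. Use Setting II if $n\ge6$, and Setting I with $\mu=\|h\|_{H^1}$ if $n=5$.

Take any $\alpha\in(0,1)$ if $n=6$, and take $\alpha=\theta/4$ otherwise. Then $\alpha\le\theta$ and $\alpha<(n-4)/2$. Fix $0<\nu<\alpha/20$ and put $\kappa=1-3\nu$. Constants may now depend on $\alpha$ and $\nu$.

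Let $g=w-Q_{\lambda,z}$, so that $\|g\|_2=\lambda\|\epsilon\|_2$. Lemma 8(ii) gives
$$|a|\le C\lambda D,\qquad\|\nabla\epsilon\|_2^2\le\|\epsilon\|_2\|\Delta\epsilon\|_2\le C\|g\|_2D. \tag{6.1}$$

### Step 1: the unstable mode

By (4.6), $\int_1^T\lambda^{-2}=\infty$, whether or not $T$ is finite. By (6.1) and (4.5), $\int_1^Ta^2\lambda^{-2}<\infty$. So there are times $t_k\to T$ with $a(t_k)\to0$.

Lemma 8 and (6.1) give $\mathcal E\ge-Ca^2$ and $|(a^2)'|\le CD^2$. Consequently
$$\liminf_k\mathcal E(t_k)\ge0,\qquad a(t)^2\le C\int_t^TD^2. \tag{6.2}$$

### Step 2: decay under a bootstrap assumption

We choose $\delta>0$ small, and then $\mu$ small depending on $\delta$. Constants are independent of both. By (4.2), $|\lambda(1)-1|+|z(1)|+\|g(1)\|_2\le C\mu$. Let $[1,T_1)\subset[1,T)$ be the maximal interval on which
$$|\log\lambda(t)|<1+\nu\log t,\qquad\|g(t)\|_2<\delta t^\nu. \tag{6.3}$$

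Apply Lemma 9 with $R<T_1$. By (6.1), (6.3) and Young's inequality,
$$\int_1^R\omega'\mathcal E\le C\int_1^Rs^{\kappa-1}\|g\|_2D\le\frac18\int_1^R\omega D^2+C\delta^2\int_1^\infty s^{-1-\nu}\,ds.$$
Since $\omega'=0$ beyond $R$, we obtain for *every* $t\in[R,T)$ that
$$R^\kappa\mathcal E(t)+\frac18\int_1^t\omega D^2\le C\delta^2.$$
Taking $t=t_k$ and using (6.2) gives $\int_1^T\omega D^2\le C\delta^2$, and then $a(R)^2\le C\delta^2R^{-\kappa}$. Taking $t=R$ gives $\mathcal E(R)\le C\delta^2R^{-\kappa}$. Since $R<T_1$ is arbitrary, Lemma 8(i) yields
$$\|\nabla\epsilon(t)\|_2\le C\delta t^{-\kappa/2}\quad(t<T_1),\qquad\int_1^{T_1}s^\kappa D^2\le C\delta^2. \tag{6.4}$$

Define
$$\Gamma=\int|\epsilon|Q+\|\nabla\epsilon\|_2^\theta.$$
Since $\alpha<(n-4)/2$, we have $Q\in L^{2n/(n+2\alpha)}$. The Hölder and Gagliardo–Nirenberg inequalities give $\int|\epsilon|Q\le C\|\epsilon\|_2^{1-\alpha}\|\nabla\epsilon\|_2^\alpha$. Also $\|\epsilon\|_2\le C\delta t^{2\nu}$ by (6.3). Using (6.4), and then Cauchy–Schwarz, we find
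$$\Gamma(t)\le C\delta^\alpha t^{-\alpha/2+2\nu},\qquad\int_t^{T_1}s^\nu D\Gamma\,ds\le C\delta^{1+\alpha}t^{-\alpha/2+5\nu}. \tag{6.5}$$

### Step 3: corrected modulation equations

Write $[\phi](x)=\lambda^{-n/2}\phi((x-z)/\lambda)$, which defines an isometry of $L^2$. Put $(\zeta_0,\dots,\zeta_n)=(\lambda,z)$. Then $g=\lambda[\epsilon]$ and
$$g_t=\lambda^{-1}[H\epsilon+N(\epsilon)]+F+\sum_{j=0}^n\zeta_j'[Z_j]. \tag{6.6}$$
For $n\ge5$ the $Z_j$ belong to $H^2$ and are mutually orthogonal in $L^2$. Define
$$B_j=\frac{(g,[Z_j])}{\|Z_j\|_2^2},\qquad\mathcal F_j=\frac{(F,[Z_j])}{\|Z_j\|_2^2}.$$
Since $|Z_j|\le CQ$, (4.1) and (6.5) give
$$|B_j|\le C\lambda\Gamma,\qquad|\mathcal F_j|\le C\mu\lambda/t. \tag{6.7}$$

We have $(H\epsilon,Z_j)=0$. By Lemma 8, $\lambda^{-1}\|N(\epsilon)\|_2\le CD\Gamma$ and $|\partial_t[Z_j]|\le C\lambda^{-1}D[Q]$. Thus (6.6) gives
$$B_j'=\zeta_j'+\mathcal F_j+\mathcal R_j,\qquad|\mathcal R_j|\le CD\Gamma. \tag{6.8}$$
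Since $|\lambda'B_0|\le C\lambda D\Gamma$, it follows that
$$\Big(\log\lambda-\frac{B_0}\lambda\Big)'=-\frac{\mathcal F_0}\lambda+O(t^\nu D\Gamma),\qquad(z_j-B_j)'=-\mathcal F_j+O(D\Gamma). \tag{6.9}$$
Integrating, and using (6.5) and (6.7), we obtain
$$|\log\lambda(t)|\le C\delta^\alpha+C\mu(1+\log t),\qquad|z(t)|\le Ct^\nu. \tag{6.10}$$

### Step 4: the $L^2$ estimate and global existence

Let $g^\perp=g-\sum_jB_j[Z_j]$. Pairing with $[\Psi_j]$ gives $B_j=-(g^\perp,[\Psi_j])$. Hence
$$\|g^\perp\|_2\le\|g\|_2\le C\|g^\perp\|_2.$$
Differentiate $\|g^\perp\|_2^2=\|g\|_2^2-\sum_j\|Z_j\|_2^2B_j^2$ using (6.6) and (6.8). The explicit terms in $\zeta_j'$ cancel, leaving
$$\frac12\frac d{dt}\|g^\perp\|_2^2=(H\epsilon+N(\epsilon),\epsilon)+(F,g^\perp)-\sum_j\|Z_j\|_2^2B_j\mathcal R_j.$$
By Lemma 8(i) and (6.1), the first term is at most $Ca^2\le C\lambda^2D^2$. By (6.3), $\|w\|_2\le Ct^\nu$. So the right side is at most
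$$Ct^{2\nu}D^2+C\mu t^{2\nu-1}+C\delta t^\nu D\Gamma.$$
Integrating with (4.5) and (6.5), we get
$$\|g(t)\|_2^2\le C(\mu+\delta^{2+\alpha})t^{2\nu}.$$

Choose $\delta$ small and then $\mu$ small. This estimate and (6.10) give $\|g\|_2\le\frac12\delta t^\nu$ and $|\log\lambda|\le\frac12+\nu\log t$. These bounds strictly improve (6.3), so $T_1=T$.

If $T$ were finite, (6.3) would bound $\lambda$ from below, contradicting (4.6). Hence $T=\infty$.

### Step 5: the forcing

We claim that
$$\frac{\mathcal F_j}\lambda=-\frac54\,v(0,t)\,\mathbf 1_{\{n=6,\ j=0\}}+O(t^{-1-\alpha/2+2\nu}). \tag{6.11}$$
For $n=5$ we have $F=0$, so let $n\ge6$. Write $v=\tilde v_{\lambda,z}$. By Lemma 5,
$$\rho:=\|\tilde v\|_\infty\le C(\lambda^2/t)^{(n-2)/4}.$$
Since $F=\lambda^{-1}[G(\tilde v,Q+\epsilon)]$, the first bound in (4.1) gives
$$\frac{\mathcal F_j}\lambda=\frac{(G(\tilde v,Q),Z_j)}{\lambda^2\|Z_j\|_2^2}+O(\Gamma/t).$$
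The function $G$ is symmetric, so $|G(\tilde v,Q)|\le pQ^{p-1}|\tilde v|$. For $n\ge7$ the first term is therefore $O(\lambda^{-2}\rho)=O(t^{-5/4+\nu})$. This proves (6.11) in that case.

For $n=6$ we also have $G(\tilde v,Q)-2Q\tilde v=N(\tilde v)-f(\tilde v)=O(\tilde v^2)$. Thus
$$\int|G(\tilde v,Q)-2Q\tilde v|\,Q\le C\int\min(\rho^2,\rho Q)\,Q\le C\rho^{3/2},$$
where we split the last integral at $|y|=\rho^{-1/4}$. Moreover, Lemma 5 gives
$$|\lambda^{-2}\tilde v(y)-v(0,t)|\le Ct^{-3/2}(\lambda|y|+|z|).$$
Since $\int(1+|y|)Q^2<\infty$ and $\lambda+|z|\le Ct^\nu$, we conclude that
$$\frac{\mathcal F_j}\lambda=\frac{2(Q,Z_j)}{\|Z_j\|_2^2}\,v(0,t)+O(t^{-3/2+\nu}+\Gamma/t).$$
Here $(Q,Z_j)=0$ for $j\ge1$, and $(Q,Z_0)=-\|Q\|_2^2$. The substitution $s=|y|^2/24$ gives
$$\frac{\|Q\|_2^2}{\|Z_0\|_2^2}=\frac{\int_0^\infty s^2(1+s)^{-4}\,ds}{4\int_0^\infty s^2(1-s)^2(1+s)^{-6}\,ds}=\frac{1/3}{8/15}=\frac58.$$
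This proves (6.11).

### Step 6: conclusion

Insert (6.11) into (6.9), and use (6.5) and (6.7). There are $\ell>0$ and $z_\infty$ such that
$$\big|\log(\lambda(t)/\lambda_*(t))\big|+|z(t)-z_\infty|\le Ct^{-\alpha/2+5\nu}.$$
Since $\lambda^{-1}\le Ct^\nu$, this and (6.4) give
$$\|w(t)-Q_{\lambda_*(t),z_\infty}\|_{\dot H^1}\le Ct^{-\gamma},\qquad\gamma=\alpha/2-6\nu>0.$$
For $n=6$, this $\gamma$ can be taken arbitrarily close to $1/2$.

For the $L^\infty$ asymptotics, fix a large $t$, write $\lambda_*=\lambda_*(t)$, and put
$$\hat u(y,s)=\lambda_*^{\frac{n-2}2}u(\lambda_*y+z_\infty,\ t+\lambda_*^2s).$$
We have $\lambda_*^2=o(t)$ and $|(\log\lambda_*)'|\le C/t$. Hence $\|\hat u(-1)-Q\|_X\le C\mu+o(1)$. By Lemma 6 and $L^q$ smoothing, $\hat u(0)$ is bounded in $W^{1,\infty}$, uniformly in $t$.

The estimate just proved and Lemma 5 give $\hat u(0)\to Q$ in $L^{p+1}+L^\infty$. With the Lipschitz bound, the convergence is uniform. Therefore $\lambda_*^{(n-2)/2}\|u(t)\|_\infty\to1$.

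In particular $u$ does not dissipate, since $\lambda_*^2=o(t)$. This completes the proofs of Theorems 2 and 3. ∎

## 7. Proofs of Theorem 1 and Corollary 4

*Proof of Theorem 1.* Let $n=6$, and let $h=u_0-Q$ be small in $\dot H^1$. By Theorem 2, only threshold solutions need to be considered. Theorem 3 applies to them, and $\|v(t)\|_{\dot H^1}\to0$ by Lemma 5. It remains to evaluate $\int_1^tv(0,s)\,ds$.

**The nonlinear part is integrable.** By Hölder's and Sobolev's inequalities,
$$\frac d{dt}\|\nabla v\|_2^2+\|\Delta v\|_2^2\le\|v\|_4^4\le C\|\nabla v\|_2^2\|\Delta v\|_2^2.$$
Smallness of $h$ gives $\int_0^\infty\|\Delta v\|_2^2\,dt<\infty$.

The time integral of the heat kernel is
$$k_t(x)=\int_0^t(4\pi s)^{-3}e^{-|x|^2/4s}\,ds=\frac{1+|x|^2/4t}{4\pi^3|x|^4}\,e^{-|x|^2/4t}\le\frac1{4\pi^3|x|^4}.$$
Duhamel's formula, Tonelli's theorem and Rellich's inequality now give
$$\int_0^\infty|v(0,t)-(e^{t\Delta}h)(0)|\,dt\le\frac1{4\pi^3}\int_0^\infty\!\!\int\frac{v^2}{|x|^4}\,dx\,dt\le C\int_0^\infty\|\Delta v\|_2^2\,dt<\infty.$$

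**The linear part.** We have $\int_1^t(e^{s\Delta}h)(0)\,ds=(h,k_t-k_1)$. Write
$$4\pi^3k_t(x)=|x|^{-4}\mathbf 1_{\{|x|<\sqrt t\}}+t^{-2}\psi(x/\sqrt t),$$
where $\psi$ is bounded and rapidly decreasing. The last term tends weakly to zero in $L^{3/2}$, and $h\in L^3$. Also $\int_{|x|>1}Q|x|^{-4}<\infty$. Therefore
$$\int_1^tv(0,s)\,ds=\frac1{4\pi^3}I(\sqrt t)+\text{constant}+o(1).$$
After changing $\ell$, this gives the formula in case 3.

**Convergence.** The family $Q_{\lambda(t),z_\infty}$ converges in $\dot H^1$ exactly when $\lambda(t)$ has a limit in $(0,\infty)$. This is the stated criterion. If $u_0\in L^r$ with $1\le r<3$, the integral defining $I$ converges absolutely by Hölder's inequality.

**Genericity.** The threshold graph is homeomorphic to the ball $\mathcal B\subset\dot H^1\cap Y^\perp$. Let $I_r$ denote $I$ with $r$ in place of $u_0$. For $u_0=Q+\varphi(r)Y+r$ we have $I(R)=I_r(R)+O(1)$.

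For each integer $k$, the two sets $\{r\in\mathcal B:\sup_R(\pm I_r(R))>k\}$ are open. To see that they are dense, choose $\psi_0\in\dot H^1\cap Y^\perp$ equal to $|x|^{-2}/\log|x|$ for large $|x|$. Then $I_{\psi_0}(R)\to+\infty$. For $r$ in the dense subspace $H^1\cap Y^\perp$ and any $\varepsilon>0$, it follows that $I_{r\pm\varepsilon\psi_0}(R)\to\pm\infty$.

By Baire's theorem, $I$ is generically unbounded both above and below. ∎

*Proof of Corollary 4.* By uniqueness and scaling, $v_*$ is self-similar, so $v_*(0,t)=A/t$. Put $d=v-v_*$. Since $h-h_*\in L^2$, Duhamel's formula gives $d(1)\in L^2$.

We have $d_t=\Delta d+Vd$, where $|V|\le1/(4t)$ by Lemma 5 and smallness. Comparison gives
$$|d(t)|\le t^{1/4}e^{(t-1)\Delta}|d(1)|=O(t^{-5/4}).$$
Hence $\int_1^tv(0,s)\,ds=A\log t+\text{constant}+o(1)$. Theorem 3 gives the result. ∎
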